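\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}

\begin{document}

\title{Irreducible local systems of every rank on curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth projective curve of genus $g\geq 2$ over every finite field carries geometrically irreducible $\ell$-adic local systems of every rank. Equivalently, its function field has everywhere unramified absolutely cuspidal automorphic representations of $\GL_n$ for all $n$. Outside of ranks 3 and 4 in genus 2 over $\FF_2$, their number is at least $\frac1{20}(q-1)$ times the mass of the stack of vector bundles of that rank and of a fixed degree.
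\end{abstract}
\maketitle

\section{Introduction}

The problem of counting $\ell$-adic local systems on a curve over a finite field goes back to Drinfeld \cite{Dr}. It was shaped by conjectures of Deligne \cite{De}, and it is closely tied to the enumeration of indecomposable vector bundles and of Higgs bundles \cite{Sc,Me,Yu}. For projective curves there is now an exact recursion for the count. The recursion involves subtractions, and it does not show whether the answer is nonzero.

In this paper we show that in genus at least two the answer is never zero.

\subsection{Existence of irreducible local systems}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, and let $\ell\nmid q$ be a prime. Let $C_n(X)$ be the number of isomorphism classes of irreducible rank $n$ lisse $\Ql$-sheaves on $\overline X=X\otimes\overline{\FF}_q$ which are fixed by Frobenius. These are exactly the pullbacks of the geometrically irreducible lisse sheaves on $X$.

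When $g\leq 1$, the geometric fundamental group is abelian and $C_n(X)=0$ for $n\geq2$.

When $g\geq 2$, the number $C_2(X)$ was computed by Drinfeld \cite{Dr}. For general $n$, Yu \cite[Th\'eor\`eme 1.1]{Yu} showed that $C_n(X)$ is a universal polynomial in the Weil numbers of $X$, with dominant term $q^{(g-1)n^2+1}$. Hence $C_n(X)>0$ once $q$ is large in terms of $g$ and $n$. For a given curve this produces a local system of rank $n$ after an extension of the constant field which depends on $n$. To our knowledge it was open whether the extension is ever needed.

\begin{theorem}\label{thm-existence}
Let $X$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over a finite field $\FF_q$. For every $n\geq 1$ and every prime $\ell\nmid q$ there is a geometrically irreducible lisse $\Ql$-sheaf of rank $n$ on $X$.
\end{theorem}

The Langlands correspondence \cite{La}, in the form recalled in \cite[\S1.2]{Yu}, turns this into the following statement.

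\begin{corollary}
Let $F$ be a global function field of genus at least 2. For every $n\geq1$ there is an everywhere unramified cuspidal automorphic representation of $\GL_n(\mathbb A_F)$ which stays cuspidal after every finite extension of the constant field.
\end{corollary}

\subsection{A uniform lower bound}

Let $h=|\Jac(X)(\FF_q)|$, let $\zeta$ be the zeta function of $X$, and set
\[
m_n=q^{(g-1)(n^2-1)}\zeta(2)\zeta(3)\cdots\zeta(n),\qquad m_1=1 .
\]
The stack of vector bundles of rank $n$ and a fixed degree has mass $hm_n/(q-1)$. All but two cases of Theorem~\ref{thm-existence} follow from a comparison with this mass.

\begin{theorem}\label{thm-bound}
Let $g\geq 2$ and $n\geq 1$, and assume that $(g,q,n)\neq(2,2,3),(2,2,4)$. Then
\[
C_n(X)\geq \tfrac1{20}\,h\,m_n .
\]
\end{theorem}

\begin{remark}
In the two excluded cases we prove existence but not this bound, see Proposition~\ref{prop-34}. We have not optimised the constant, and we make no claim about the monodromy groups beyond irreducibility.
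\end{remark}

\begin{remark}
The main input is Yu's evaluation of the Arthur trace formula (Theorem~\ref{thm-Yu}). It writes the number of indecomposable bundles as $C_n(X)$ plus contributions of lower rank. We bound the number of indecomposable bundles from below by removing the direct sums from the stack of all bundles. We bound the contributions of lower rank from above by counting Whittaker coefficients. Two monotonicity arguments then reduce all $(g,q,n)$ to a few evaluations of explicit expressions. No enumeration of curves is needed.
\end{remark}

\subsection{Notation}

From now on $g\geq2$. We write
\[
Q=q^{g-1},\qquad \chi=2g-2,\qquad \kappa=\frac q{q-1},\qquad W=(1+\sqrt q)^{2g}.
\]
Let $X_k=X\otimes\FF_{q^k}$, $\nu_k=|X(\FF_{q^k})|$ and $h_k=|\Jac(X)(\FF_{q^k})|$. Class field theory gives $C_1(X_k)=h_k$. We abbreviate $C_n=C_n(X)$ and $c_n=C_n/h$.

A function of $(g,q)$ is called \emph{decreasing} if it is non-increasing in each variable for $g,q\geq 2$. For $(g,q)\neq(2,2)$ we have $Q\geq3$, and a decreasing function is at most its value at $(2,3)$ or at $(3,2)$. Decimal entries in tables are rounded up.

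\section{Zeta functions, bundles and cusp forms}

\subsection{Zeta functions}

Let $b_j$ be the number of effective divisors of degree $j$ on $X$. By Weil's theorem
\[
Z(t)=\sum_{j\geq0}b_jt^j=\frac{P(t)}{(1-t)(1-qt)},\qquad P(t)=\prod_{i=1}^g(1-x_it+qt^2),
\]
with real numbers $|x_i|\leq2\sqrt q$. We have $\zeta(i)=Z(q^{-i})$, $h=P(1)\leq W$ and $h_2=hP(-1)$. Moreover $P(-1)\leq W$ and $h_k\leq(1+q^{k/2})^{2g}$. For $i\geq2$ put
\[
\zeta^+(i)=\frac{(1+q^{1/2-i})^{2g}}{(1-q^{-i})(1-q^{1-i})},\qquad \rho_i=\frac W{\zeta^+(i)} .
\]
The functions
\begin{equation}\label{eq-decreasing}
\kappa,\qquad 1/Q,\qquad \chi/Q,\qquad W/Q^3,\qquad (1+q)^{2g}/Q^4,\qquad \zeta^+(2)/Q
\end{equation}
are all decreasing.

\begin{lemma}\label{lm-zeta}
For $i\geq2$ we have
\[
1\leq(1-q^{-i})^{-\nu_1}\leq\zeta(i)\leq\zeta^+(i),\qquad h\leq\rho_i\zeta(i).
\]
Moreover $\zeta(i)\leq\zeta(2)\leq Q^3$ and $\zeta(2)\zeta(3)\leq 0.3\,Q^6$. If $(g,q)=(2,2)$, then $\zeta(2)\leq64/9$.
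\end{lemma}
\begin{proof}
The first chain follows from the Euler product and Weil's theorem. For $t=q^{-i}$ the derivative of $x\mapsto(q+1-x)/(1-xt+qt^2)$ has the sign of $-(1-t)(1-qt)<0$. So $h/\zeta(i)$ is largest when all $x_j=-2\sqrt q$, and then it equals $\rho_i$.

If $(g,q)\neq(2,2)$, then \eqref{eq-decreasing} gives $\zeta^+(2)\leq4.2\,Q$. This implies the remaining claims, since $Q\geq3$. If $(g,q)=(2,2)$, then $X$ is a double cover of $\mathbb P^1$. Comparing Euler factors gives $\zeta(i)\leq\zeta_{\mathbb P^1}(i)^2$, so $\zeta(2)\leq(8/3)^2$ and $\zeta(3)\leq(32/21)^2$.
\end{proof}

\begin{definition}
A number $H\geq h$ is \emph{admissible} if $b_j\leq Hq^j/((q-1)Q)$ for all $j\geq0$.
\end{definition}

\begin{lemma}\label{lm-admissible}
The number $W$ is admissible. If $(g,q)=(3,2)$, then $83$ is admissible. If $(g,q)=(2,2)$, then $\nu_1\leq6$, and the number $12$, $16$ or $20$ is admissible according as $\nu_1\leq4$, $\nu_1=5$ or $\nu_1=6$.
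\end{lemma}
\begin{proof}
The series $Z(t)$ is dominated coefficientwise by $(1+\sqrt q\,t)^{2g}/((1-t)(1-qt))$. Hence $b_j\leq q^j\kappa(1+q^{-1/2})^{2g}$, which is the first claim.

Let $q=2$. The positive numbers $3-x_i$ have sum $3g-3+\nu_1$ and product $h$. Therefore $h\leq((3g-3+\nu_1)/g)^g$. For $j>\chi$ we have $b_j=h(2^{j+1-g}-1)$, so only $j\leq\chi$ needs checking.

In genus 2 the double cover of $\mathbb P^1$ gives $\nu_1\leq6$, and $h\leq12,16,20$ in the three cases. Here $b_0=1$, $b_1=\nu_1$ and $b_2=h+2$.

A curve of genus 3 is hyperelliptic or a plane quartic, so $\nu_1\leq7$ and $h\leq81$. It has at most one pencil of degree 2, so $b_2\leq h+2$. Riemann--Roch gives $b_3=h+2\nu_1$ and $b_4=3h+4$.
\end{proof}

\subsection{Indecomposable bundles}

The \emph{mass} of a set of isomorphism classes of bundles is the sum of the numbers $1/|\Aut E|$. By the Siegel formula \cite{HN,DR}, the bundles of rank $n$ and any fixed degree have mass $hm_n/(q-1)$.

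Let $A_n$ be the number of indecomposable bundles of rank $n$ and degree 1 on $X$. Over $\overline{\FF}_q$ such a bundle is a sum of Galois conjugate indecomposables of equal degree. It is therefore geometrically indecomposable. Put
\[
\gamma_{n,k}=\sum_{e\equiv-k \bmod n}q^{-\max(0,\;|e|-(g-1)k(n-k))}.
\]
At most $\chi k(n-k)/n+1$ terms are equal to 1. For $n\geq3$ each of the two tails is at most $4/7$, so
\begin{equation}\label{eq-gamma}
\gamma_{n,k}\leq \chi k(n-k)/n+15/7\leq\chi k+3 .
\end{equation}

\begin{lemma}\label{lm-mass}
We have
\[
\frac{A_n}h\geq m_n-\frac h{q-1}\sum_{1\leq k\leq n/2}\gamma_{n,k}\,m_km_{n-k}.
\]
\end{lemma}
\begin{proof}
Every bundle has at least $q-1$ automorphisms. So $A_n/(q-1)$ is at least the total mass minus the mass of the decomposable bundles.

A decomposable bundle has the form $E_1\oplus E_2$, with $E_1$ of some rank $k\leq n/2$. Put $e=n\deg E_1-k$. By Riemann--Roch, one of $\Hom(E_1,E_2)$ and $\Hom(E_2,E_1)$ has dimension at least $|e|-(g-1)k(n-k)$. Counting triangular automorphisms gives
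\[
|\Aut(E_1\oplus E_2)|\geq|\Aut E_1|\,|\Aut E_2|\;q^{\max(0,\;|e|-(g-1)k(n-k))}.
\]
Now sum over $E_1$ and $E_2$ using the Siegel formula.
\end{proof}

\subsection{An upper bound via Whittaker coefficients}

The next bound uses the Fourier expansion of cusp forms due to Shalika and Piatetski-Shapiro \cite{Sh,PS}. We apply it to bundles with a nonzero section, as in Laumon's geometric interpretation \cite{Lm}.

\begin{proposition}\label{prop-whittaker}
The number $C_n$ is at most the coefficient of $t^{n^2(g-1)+1}$ in $Z(t)Z(t^2)\cdots Z(t^n)$. In particular, for every admissible $H$,
\[
C_n\leq\kappa H\,m_n\qquad\text{and}\qquad C_n\leq qQ\,h\,m_n .
\]
\end{proposition}
\begin{proof}
Let $F$ be the function field of $X$, with ad\`eles $\mathbb A$ and integral ad\`eles $\mathbb O$. The degree of an id\`ele is the degree of its divisor. Let $G^e\subset\GL_n(\mathbb A)$ be the set of matrices whose determinant has degree $e=n(g-1)+1$. Fix an id\`ele $a$ of degree 1.

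By \cite{La}, the local systems counted by $C_n$ give everywhere unramified cuspidal representations $\pi_i$. We normalise them to have central character trivial on $a$, and choose spherical vectors $f_i\in\pi_i$. By Schur's lemma the twists $\pi_i\otimes\xi^{\deg\det}$ with $\xi^n=1$ are pairwise non-isomorphic. So the functions $f_i\,\xi^{\deg\det}$ are linearly independent. Averaging over $\xi$ against $\xi^{-e}$ and using invariance under $a$, we see that the restrictions $f_i|_{G^e}$ are linearly independent.

Let $f$ be a linear combination of the $f_i$. Its Fourier expansion is
\[
f(y)=\sum_{\gamma\in N(F)\backslash M(F)}\mathcal W_f(\gamma y).
\]
Here $N$ is the upper unitriangular group, $M$ is the group of matrices with last row $(0,\dots,0,1)$, and $\mathcal W_f$ is the Whittaker function for an additive character of $\mathbb A/F$ with conductor given by a canonical divisor $K_X$.

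For $y\in G^e$, the row vectors $v\in F^n$ with $vy\in\mathbb O^n$ are the sections of a bundle of rank $n$ and degree $e$. By Riemann--Roch there is a nonzero one. After multiplying $y$ on the left by an element of $\GL_n(F)$, we may thus assume that its last row is integral. Each $\gamma y$ has the same last row. Hence $\gamma y\in N(\mathbb A)\,\tau\,\GL_n(\mathbb O)$ for some $\tau=\operatorname{diag}(\tau_1,\dots,\tau_n)\in G^e$ with $D_n=\operatorname{div}\tau_n$ effective.

Invariance under $N(\mathbb O)$ forces $\mathcal W_f(\tau)=0$ unless the divisors $D_i=\operatorname{div}(\tau_i/\tau_{i+1})+K_X$, for $i<n$, are effective too. The value $\mathcal W_f(\tau)$ depends only on $(D_1,\dots,D_n)$, and
\[
\sum_{i=1}^n i\deg D_i=e+\chi\binom n2=n^2(g-1)+1 .
\]
So $f|_{G^e}$ vanishes as soon as $\mathcal W_f$ vanishes on all tuples of effective divisors satisfying this equation. This proves the first claim.

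If $b_j\leq Bq^j$ for all $j$, then the number of such tuples is at most $Bq^{n^2(g-1)+1}\zeta(2)\cdots\zeta(n)=BqQm_n$. We may take $B=H/((q-1)Q)$. We may also take $B=h$, since a linear system of degree $j\geq1$ on $X$ has dimension at most $j-1$.
\end{proof}

\section{The estimate}

\subsection{Yu's formula}

For a partition $\lambda=(1^{a_1},2^{a_2},\dots)$ put $L(\lambda)=\sum_ja_j$ and $S_j(\lambda)=\sum_ia_i\min(i,j)$. We write $[z^a]$ for the coefficient of $z^a$.

\begin{theorem}[{\cite[Th\'eor\`emes 1.2 and 1.3]{Yu}}]\label{thm-Yu}
We have $n\chi A_n=\sum_{l\mid n}\mu(l)\,T_l$, where
\[
T_l=\sum_{\lambda\vdash n}\frac1{L(\lambda)}\prod_{j\geq1}[z^{a_j}]\exp\Big(\chi S_j(\lambda)\sum_{s\geq1}\ \sum_{k\geq1,\ l\mid k}\frac{s\,C_s(X_k)}k\,z^{sk}\Big).
\]
In particular
\begin{align}
A_2/h&=c_2+\tfrac12\chi h+1,\label{eq-Yu2}\\
A_3/h&=c_3+2\chi hc_2+\tfrac12\chi^2h^2+\tfrac12\chi h_2+\chi h+1.\label{eq-Yu3}
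\end{align}
\end{theorem}

For larger $n$ we use an inequality without signs. Define
\[
v_d=\sum_{sk\mid d}\frac{C_s(X_k)}{k^2},
\]
where the sum runs over pairs $(s,k)$ of positive integers. Thus $v_1=h$.

\begin{lemma}\label{lm-tree}
We have $A_n\leq v_n+R_n$, where
\[
R_n=\sum_{r=2}^n\frac{\chi^{r-1}n^{r-2}}{r!}\sum_{\substack{n_1+\dots+n_r=n\\ n_i\geq1}}\ \prod_{i=1}^rn_iv_{n_i}.
\]
\end{lemma}
\begin{proof}
Expand the exponentials. Then $T_1$ is a sum over $r\geq1$ and over ordered $r$-tuples of triples $(j_i,s_i,k_i)$ with $\sum j_is_ik_i=n$. Such a tuple determines $\lambda$ by $a_j=\sum_{i:\,j_i=j}s_ik_i$, and it contributes
\[
\frac1{r!\,L(\lambda)}\prod_{i=1}^r\chi S_{j_i}(\lambda)\frac{s_iC_{s_i}(X_{k_i})}{k_i}\geq0 .
\]
The sum $T_l$ consists of the tuples for which $l$ divides every $k_i$. So the M\"obius sum retains exactly the tuples with $\gcd(k_1,\dots,k_r)=1$, and $n\chi A_n\leq T_1$.

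We have $S_j(\lambda)\leq n$ and $S_j(\lambda)\leq jL(\lambda)$. Hence $L(\lambda)^{-1}\prod_iS_{j_i}(\lambda)\leq n^{r-1}\prod_ij_i$. Put $n_i=j_is_ik_i$, so that $j_is_i/k_i=n_i/k_i^2$. Summing over the triples with given $n_i$ gives the claim, with $r=1$ contributing $v_n$.
\end{proof}

\subsection{Rank two}

Here the count is due to Drinfeld \cite{Dr}. We need it in the following form.

\begin{lemma}
We have
\begin{equation}\label{eq-c2}
c_2=m_2-\frac{qQ\,h}{(q-1)(q^2-1)}+\sum_{i=1}^{g-1}b_{2i-1}-(g-1)h-1 .
\end{equation}
If $g=2$, then $c_2=q^3-x_1x_2$.
\end{lemma}
\begin{proof}
An unstable bundle of rank 2 and degree 1 is canonically an extension of a line bundle $L_2$ by a line bundle $L_1$, with $e=\deg L_1-\deg L_2$ odd and positive. For fixed $(L_1,L_2)$ these bundles have mass $q^{g-1-e}/(q-1)^2$. Stable bundles of degree 1 have $q-1$ automorphisms, so their number is $hm_2-h^2qQ/((q-1)(q^2-1))$.

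The indecomposable bundles with given $(L_1,L_2)$ correspond to the lines in $\Ext^1(L_2,L_1)$. By Serre duality there are $hb_{\chi-e}$ of them for each $e$. Now \eqref{eq-Yu2} gives \eqref{eq-c2}.

For $g=2$ put $u=x_1+x_2$. The first two terms of \eqref{eq-c2} add up to $(q+1)(q^2+1)-qu$. Also $b_1=q+1-u$ and $h=(q+1)^2-(q+1)u+x_1x_2$. The formula follows.
\end{proof}

\begin{lemma}\label{lm-22}
If $(g,q)=(2,2)$, then $c_2\geq6$ and $v_2\leq16h$.
\end{lemma}
\begin{proof}
The numbers $u=x_1+x_2=3-\nu_1$ and $w=x_1x_2$ are integers, and $w\leq u^2/4\leq9/4$. So $c_2=8-w\geq6$. Next,
\[
v_2/h=c_2+1+P(-1)/4=\tfrac{45}4+\tfrac34(u-w).
\]
The inequality $\nu_2=13-u^2+2w\geq\nu_1$ gives $u-w\leq(10+3u-u^2)/2\leq6$.
\end{proof}

\begin{proposition}\label{prop-2}
We have $c_2\geq m_2/10$.
\end{proposition}
\begin{proof}
For $(g,q)=(2,2)$ use $c_2\geq6$ and $m_2\leq8\cdot64/9$. For $g=2$ and $q\geq3$ use $c_2\geq q^3-4q$ and $m_2\leq3.42\,q^3$.

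Let $g\geq3$. Riemann--Roch gives $b_j\geq h(q^{j+1-g}-1)/(q-1)$. Inserting this in \eqref{eq-c2} yields $c_2\geq m_2-(\kappa(g-1)+\frac16)h-1$. By Lemma~\ref{lm-zeta},
\[
1-\frac{c_2}{m_2}\leq\Big(\kappa(g-1)+\frac16\Big)\frac{\rho_2}{Q^3}+\frac1{64}.
\]
We have $\rho_2=(1-q^{-1})(1-q^{-2})\,y^g$ with $y=q^3/(q-\sqrt q+1)^2\leq16q/9$. For $q=2$ the first term on the right decreases with $g$ and is less than $0.79$ at $g=3$. For $q\geq3$, replacing $\rho_2$ by $(16q/9)^g$ gives a bound which is largest at $(3,3)$, where it is less than $0.66$.
\end{proof}

Clifford's theorem gives $b_{2i-1}\leq h(q^i-1)/(q-1)$ for $1\leq i\leq g-1$. So \eqref{eq-c2} also yields
\begin{equation}\label{eq-beta}
c_2\leq m_2+\beta h,\qquad\beta=\sum_{i=1}^{g-1}\frac{q^i-1}{q-1}-\frac{qQ}{(q-1)(q^2-1)}-(g-1)\leq\frac43Q-\frac\chi2 .
\end{equation}
For $g=2$ we have $\beta<0$. At $(2,3)$ we have $\beta=-9/16$, and at $(3,2)$ we have $\beta=-2/3$.

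\subsection{Rank three}

\begin{proposition}\label{prop-3}
If $(g,q)\neq(2,2)$, then $c_3\geq m_3/20$.
\end{proposition}
\begin{proof}
Put $\delta=\max(0,2\chi\beta+\chi^2/2)$. Combining \eqref{eq-Yu3}, Lemma~\ref{lm-mass}, \eqref{eq-gamma} and \eqref{eq-beta} gives
\[
1-\frac{c_3}{m_3}\leq\Big(\frac{2\chi/3+15/7}{q-1}+2\chi\Big)\frac h{Q^5\zeta(3)}+\frac{\delta h^2}{Q^8\zeta(2)\zeta(3)}+\frac{\chi(1+q)^{2g}/2+\chi W+1}{Q^8}.
\]
We bound the three terms as follows.
\[
\begin{array}{l|c|c|ccc}
\text{range}&\text{bound for }\delta&\text{bound for }h/\zeta(i)&\text{first}&\text{second}&\text{third}\\\hline
g=2,\ q=3&0&\rho_i&0.88&0&0.06\\
g=2,\ q\geq4&2&W&0.41&0.21&0.02\\
g=3,\ q=2&8/3&\rho_i&0.62&0.03&0.04\\
g\geq4,\ q=2&8\chi Q/3&\rho_i&0.12&0.07&0.01\\
g\geq3,\ q\geq3&8\chi Q/3&W&0.08&0.39&0.01
\end{array}
\]
Each row is evaluated at the smallest $(g,q)$ in its range. In the second and fifth rows this suffices by \eqref{eq-decreasing}. In the fourth row it suffices because raising $g$ by one doubles $Q$, multiplies $\rho_2$ and $\rho_3$ by less than $5$, and multiplies $\chi$ by at most $4/3$. The entries in every row add up to at most $0.94$.
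\end{proof}

\subsection{The size of the lower-rank contributions}

\begin{lemma}\label{lm-eps}
For $d\geq2$ we have $v_d-C_d\leq\varepsilon_dQ^{d^2-1}$, where
\[
\varepsilon_2=4Q,\qquad\varepsilon_3=\tfrac13,\qquad
\varepsilon_4=\begin{cases}1/3&Q=2\\1/20&Q\geq3,\end{cases}\qquad
\varepsilon_5=10^{-4},\qquad\varepsilon_d=10^{-2}\quad(d\geq6).
\]
\end{lemma}
\begin{proof}
We have $v_2-C_2=h+h_2/4\leq W+(1+q)^{2g}/4\leq4Q^4$ by \eqref{eq-decreasing}. Let $d\geq3$. For a prime power $u$ define $B_1(u)=(1+u^{-1/2})^{2g}$ and
\[
B_s(u)=\frac{B_1(u)}{1-u^{-1}}\prod_{i=2}^s\frac{(1+u^{1/2-i})^{2g}}{(1-u^{-i})(1-u^{1-i})}\qquad(s\geq2).
\]
Weil's bound and Proposition~\ref{prop-whittaker}, applied to $X_k$, give $C_s(X_k)\leq B_s(q^k)\,q^kQ^{ks^2}$. Hence
\begin{equation}\label{eq-eps}
\frac{v_d-C_d}{Q^{d^2-1}}\leq\sum_{\substack{sk\mid d\\(s,k)\neq(d,1)}}\frac{B_s(q^k)}{k^2}\;q^k\,Q^{ks^2-d^2+1}.
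\end{equation}
The pairs in this sum satisfy $ks^2\leq d^2/2$ and $k(s^2+1)\leq d^2/2+2$. For $d=3$ they satisfy $ks^2\leq3$. The function $B_s(u)$ decreases with $u$, and raising $g$ by one multiplies it by at most $\prod_{i\geq1}(1+2^{1/2-i})^2<10.5$. So every term of \eqref{eq-eps} is decreasing, and it suffices to evaluate at $(2,2)$.

There the right side, multiplied by $2^{d^2-1}$, is at most $58$, $8900$ and $113$ for $d=3,4,5$. For $d\geq6$ we use $B_s(2)\leq1310$ and $B_s(2^k)\leq21$ for $k\geq2$. These give the bound
\[
2620\,d\,2^{d^2/4}+21\,d^2\,2^{d^2/2}\leq10^{-2}\,2^{d^2-1}.
\]
Finally let $d=4$. Passing from $(2,2)$ to $(2,3)$ multiplies each term of \eqref{eq-eps} by at most $(2/3)^5$. Passing to $(3,2)$ multiplies it by at most $10.5/2^7$. This gives the value $1/20$.
\end{proof}

Put $\phi(b)=bQ^{b^2}$. Let $\theta=3/2$ if $q=2$ and $g\geq3$, and let $\theta=1$ otherwise. The next lemma lets us shrink a part of size $d$ to size 1 while enlarging the largest part.

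\begin{lemma}\label{lm-merge}
For $b\geq d\geq1$ with $(b,d)\neq(2,2)$ we have
\[
\phi(b)\cdot d\,v_d\leq h\,\phi(b+d-1).
\]
For $b=d=2$ the same holds with an extra factor $\theta$ on the right.
\end{lemma}
\begin{proof}
For $d=1$ this is an equality. For $d=2$ both claims follow from $v_2\leq\frac34\theta hQ^5$, because $\frac32\theta\leq Q^2$. At $(g,q)=(2,2)$ this inequality follows from Lemma~\ref{lm-22}. Otherwise \eqref{eq-beta} gives
\[
\frac{v_2}{hQ^5}\leq\frac{Q^3\zeta^+(2)+\max(\beta,0)W+1+W/4}{Q^5}.
\]
Use $\beta<0$ for $g=2$ and at $(3,2)$, and $\beta\leq4Q/3$ elsewhere. By \eqref{eq-decreasing} the right side is at most $0.45$ if $q\geq3$. It is at most $1.08$ at $(3,2)$, and at most $0.86$ if $q=2$ and $g\geq4$.

For $d\geq3$ it suffices to show $dv_d\leq hQ^{(d-1)(3d-1)}$. Proposition~\ref{prop-whittaker} and Lemma~\ref{lm-eps} give
\[
dv_d\leq d\,h\,Q^{d^2-1}\big(Q^2\zeta(2)\cdots\zeta(d)+\tfrac13\big).
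\]
We apply Lemma~\ref{lm-zeta}. For $d=3$ the right side is at most $hQ^8(0.9\,Q^8+1)\leq hQ^{16}$. For $d\geq4$ it is at most $2d\,hQ^{d^2+3d-2}$, and $2d\leq Q^{2d^2-7d+3}$.
\end{proof}

\subsection{Summing the contributions}

\begin{proposition}\label{prop-large}
Suppose that $n\geq6$, or that $n\geq4$ and $(g,q)\neq(2,2)$. Then $c_n\geq m_n/20$.
\end{proposition}
\begin{proof}
Let $H=20$ at $(2,2)$, $H=83$ at $(3,2)$, and $H=W$ otherwise. Let $\bar\zeta=64/9$ at $(2,2)$ and $\bar\zeta=\zeta^+(2)$ otherwise. Then $H$ is admissible, $H\leq3Q^3$ and $\zeta(2)\leq\bar\zeta\leq Q^3$. Put $K=\kappa H+4Q$. Proposition~\ref{prop-whittaker} and Lemma~\ref{lm-eps} show that $v_b\leq Km_b$ for all $b\geq1$.

Consider a composition $n=n_1+\dots+n_r$ with $r\geq2$ and largest part $b$. Since $\zeta(i)\geq1$, we have $bv_b/m_n\leq K\phi(b)Q^{-n^2}$. Apply Lemma~\ref{lm-merge} to the other parts one at a time. The factor $\theta$ occurs at most once, because afterwards the largest part is at least 3. Thus
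\[
\frac1{hm_n}\prod_{i=1}^rn_iv_{n_i}\leq\theta KH^{r-2}\phi(n-r+1)\,Q^{-n^2}.
\]
There are $\binom{n-1}{r-1}$ such compositions. Hence $R_n/(hm_n)\leq\theta U_n$, where
\[
U_n=\sum_{r=2}^nu_{n,r},\qquad u_{n,r}=\frac{K\chi^{r-1}(nH)^{r-2}(n-r+1)}{r!\;Q^{(r-1)(2n-r+1)}}\binom{n-1}{r-1}.
\]
On the other hand, Lemma~\ref{lm-mass} and \eqref{eq-gamma} give $A_n/(hm_n)\geq1-V_n$, where
\[
V_n=\frac H{q-1}\sum_{1\leq k\leq n/2}\frac{(\chi k+3)\,\bar\zeta^{\,k-1}}{Q^{2k(n-k)+1}}.
\]
By Lemmas~\ref{lm-tree} and~\ref{lm-eps} we conclude that
\begin{equation}\label{eq-main}
1-\frac{c_n}{m_n}\leq\theta U_n+V_n+\varepsilon_n .
\end{equation}

\emph{Dependence on $n$.} Let $n\geq4$. We have
\[
\frac{u_{n+1,r}}{u_{n,r}}=\Big(1+\frac1n\Big)^{r-2}\,\frac{n(n-r+2)}{(n-r+1)^2}\;Q^{-2(r-1)}.
\]
For $r=2$ this is at most $4/9$. For $3\leq r\leq n$ it is at most $2r(5/4)^{r-2}4^{1-r}<1/2$. Also $u_{n+1,n+1}/u_{n,n}\leq3\chi HQ^{-2n-1}\leq9Q^{-5}<1/2$. Therefore $U_{n+1}\leq U_n$.

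Passing from $n$ to $n+1$ divides each term of $V_n$ by at least 4. If $n=2k+1$, one new term appears. It is at most $2\bar\zeta Q^{-2k-2}\leq1/4$ times the last term of $V_n$. Therefore $V_{n+1}\leq V_n$.

\emph{Dependence on $(g,q)$.} With $H=W$ and $\bar\zeta=\zeta^+(2)$, both $U_n$ and $V_n$ are polynomials with non-negative coefficients in the functions \eqref{eq-decreasing} and $1/(q-1)$. For example, $u_{n,r}$ is a constant times
\[
(K/Q^3)\,(\chi/Q)^{r-1}\,(H/Q^3)^{r-2}\,Q^{-(r-1)(2n-r-3)}.
\]
So $U_n$ and $V_n$ are decreasing.

It remains to make four evaluations.
\[
\begin{array}{l|c|cc|ccc}
\text{range}&\text{evaluated at }(g,q,n)&H&K&\theta U_n&V_n&\varepsilon_n\\\hline
g=q=2,\ n\geq6&(2,2,6)&20&48&0.83&0.08&0.01\\
q\geq3,\ n\geq4&(2,3,4)&56&96&0.67&0.10&0.05\\
g=3,\ q=2,\ n\geq4&(3,2,4)&83&182&0.47&0.10&0.05\\
g\geq4,\ q=2,\ n\geq4&(4,2,4)&1154&2340&0.08&0.01&0.05
\end{array}
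\]
In each range the right side of \eqref{eq-main} is at most $0.92$.
\end{proof}

\section{Genus two curves over $\FF_2$}

In this section $g=q=2$. The ranks $3$, $4$ and $5$ remain.

\subsection{Rank five}

\begin{proposition}\label{prop-5}
We have $c_5\geq m_5/20$.
\end{proposition}
\begin{proof}
Written out, the sum in Lemma~\ref{lm-tree} is
\[
R_5=8v_1v_4+12v_2v_3+30v_1^2v_3+40v_1v_2^2+\tfrac{200}3v_1^3v_2+\tfrac{50}3v_1^5 .
\]
Let $H\in\{12,16,20\}$ be as in Lemma~\ref{lm-admissible} and put $K'=2H+\frac13$. Then $v_2\leq16h$, $v_3\leq K'm_3$ and $v_4\leq K'm_4$. Summing the geometric series gives $\gamma_{5,1}=2+\frac9{31}<2.3$ and $\gamma_{5,2}=2+\frac{24}{31}<2.8$. By Lemmas~\ref{lm-mass}, \ref{lm-tree} and~\ref{lm-eps} we have $1-c_5/m_5\leq E_1+E_2+E_3+E_4+10^{-4}$, where
\begin{align*}
E_1&=\frac{8K'}{2^9\zeta(5)},&
E_2&=\frac{(192+30H)K'}{2^{16}\zeta(4)\zeta(5)},\\
E_3&=\frac{10240H^2+1067H^3+17H^4}{2^{24}\zeta(2)\zeta(3)\zeta(4)\zeta(5)},&
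E_4&=\frac{2.3\,H}{2^9\zeta(5)}+\frac{2.8\cdot(64/9)\,H}{2^{13}\zeta(4)\zeta(5)}.
\end{align*}
In the denominators use $\zeta(i)\geq1$ if $\nu_1\leq4$, and $\zeta(i)\geq(1-2^{-i})^{-\nu_1}$ otherwise. This gives the following bounds.
\[
\begin{array}{l|c|cccc|c}
&H&E_1&E_2&E_3&E_4&\text{sum}\\\hline
\nu_1\leq4&12&0.381&0.205&0.219&0.084&0.889\\
\nu_1=5&16&0.432&0.205&0.037&0.086&0.760\\
\nu_1=6&20&0.521&0.274&0.042&0.102&0.939
\end{array}
\]
In all three cases $1-c_5/m_5<0.95$.
\end{proof}

\subsection{Ranks three and four}

Here we build the local systems from those of rank two. We view local systems on $\overline X$ as representations of $\Pi=\pi_1(\overline X)$, and call them \emph{fixed} if Frobenius fixes their isomorphism class.

Let $\sigma$ be irreducible of rank 2, and let $\Ad\sigma$ be the semisimple representation on its trace zero endomorphisms. Let $\Sigma(\sigma)$ be the group of characters $\eta$ with $\sigma\otimes\eta\cong\sigma$. Taking determinants shows that it is a subgroup of $\Sigma=\Hom(\Pi,\{\pm1\})$. Its nontrivial elements are the characters occurring in $\Ad\sigma$. So $\Ad\sigma$ is irreducible if and only if $\Sigma(\sigma)=1$. We use two further facts.

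\begin{enumerate}
\item[(a)] If $\Ad\sigma\cong\Ad\sigma'$, then $\sigma'$ is a twist of $\sigma$ by a character. Indeed, the two maps to $\mathrm{PGL}_2=\mathrm{SO}_3$ are then conjugate under $\mathrm O_3=\mathrm{SO}_3\times\{\pm1\}$.
\item[(b)] A fixed $\sigma$ has at most $h$ fixed twists. Indeed, $\sigma\otimes\psi$ is fixed if and only if $\mathrm{Frob}(\psi)\psi^{-1}\in\Sigma(\sigma)$. There are at most $h|\Sigma(\sigma)|$ such $\psi$, and $\Sigma(\sigma)$ permutes them freely.
\end{enumerate}

\begin{lemma}\label{lm-nondihedral}
There is a fixed irreducible $\sigma$ of rank 2 such that $\Ad\sigma$ is irreducible.
\end{lemma}
\begin{proof}
Let $\eta\in\Sigma$ be nontrivial and fixed. We claim that at most $2h$ fixed $\sigma$ have $\eta\in\Sigma(\sigma)$.

The character $\eta$ defines an \'etale double cover $\overline Y\to\overline X$ of genus 3, with involution $\iota$. This cover has two models $Y,Y'\to X$, whose Frobenius maps differ by $\iota$. The numerators of their zeta functions are $P(t)(1\mp yt+2t^2)$ for some $y$. So their class numbers add up to $6h$.

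If $\eta\in\Sigma(\sigma)$, then $\sigma$ restricts to $\psi\oplus\psi^\iota$ on $\overline Y$, with $\psi\neq\psi^\iota$, and $\sigma$ is induced from $\psi$. If $\sigma$ is fixed, then both characters are fixed by the Frobenius of $Y$, or both by that of $Y'$. The characters fixed by the Frobenius of $Y$ are the characters of $\Jac(Y)(\FF_2)$. The number of $\iota$-invariant ones equals $|\Jac(Y)(\FF_2)^\iota|$. This is at least $h$, because the image of $\Jac(X)$ in $\Jac(Y)$ is isogenous to $\Jac(X)$. The same holds for $Y'$. So there are at most $(6h-2h)/2=2h$ pairs $\{\psi,\psi^\iota\}$, as claimed.

We are in characteristic 2, so $|\Sigma|=2^f$, where $f\leq2$ is the 2-rank of $\Jac(X)$. This rank is the degree of $P(t)$ modulo 2. If $f\leq1$, at most $2h$ fixed $\sigma$ have $\Sigma(\sigma)\neq1$, whereas $C_2\geq6h$ by Lemma~\ref{lm-22}.

If $f=2$, then $x_1x_2$ is odd. So $c_2=8-x_1x_2$ is odd, and $C_2\geq7h$. If Frobenius acts trivially on $\Sigma$, at most $3\cdot2h$ fixed $\sigma$ have $\Sigma(\sigma)\neq1$. Otherwise at most one nontrivial $\eta$ is fixed, so at most $2h$ fixed $\sigma$ have $|\Sigma(\sigma)|=2$. By (a) and (b), at most $h$ fixed $\sigma$ have $\Sigma(\sigma)=\Sigma$. In every case some fixed $\sigma$ has $\Sigma(\sigma)=1$.
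\end{proof}

\begin{proposition}\label{prop-34}
We have $C_3>0$ and $C_4>0$.
\end{proposition}
\begin{proof}
Take $\sigma$ as in Lemma~\ref{lm-nondihedral}. Then $\Ad\sigma$ is fixed and irreducible of rank 3.

Since $C_2>h$, by (b) there is a fixed irreducible $\sigma'$ of rank 2 which is not a twist of $\sigma$. By (a) and the irreducibility of $\Ad\sigma$ we have $\Hom_\Pi(\Ad\sigma,\Ad\sigma')=0$. Therefore
\[
\dim\operatorname{End}_\Pi(\sigma\otimes\sigma')=\dim\Hom_\Pi(1\oplus\Ad\sigma,\;1\oplus\Ad\sigma')=1 .
\]
In characteristic zero a tensor product of semisimple representations is semisimple. So $\sigma\otimes\sigma'$ is fixed and irreducible of rank 4.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-bound} and~\ref{thm-existence}]
For $n=1$ we have $C_1=hm_1$. Propositions~\ref{prop-2}, \ref{prop-3}, \ref{prop-large} and~\ref{prop-5} cover all other cases of Theorem~\ref{thm-bound}. Together with Proposition~\ref{prop-34} they show that $C_n(X)>0$ for all $g\geq2$, all $q$ and all $n$.
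\end{proof}

\begin{thebibliography}{HN75}

\bibitem[De15]{De} P.~Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque 369 (2015), 285--312.

\bibitem[DR75]{DR} U.~V.~Desale and S.~Ramanan, \emph{Poincar\'e polynomials of the variety of stable bundles}, Math. Ann. 216 (1975), 233--244.

\bibitem[Dr81]{Dr} V.~G.~Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981), 294--295.

\bibitem[HN75]{HN} G.~Harder and M.~S.~Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975), 215--248.

\bibitem[La02]{La} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002), 1--241.

\bibitem[Lm87]{Lm} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987), 309--359.

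\bibitem[Me20]{Me} A.~Mellit, \emph{Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures)}, Invent. Math. 221 (2020), 301--327.

\bibitem[PS75]{PS} I.~I.~Piatetski-Shapiro, \emph{Euler subgroups}, in: Lie groups and their representations, Halsted, New York, 1975, 597--620.

\bibitem[Sc16]{Sc} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016), 297--362.

\bibitem[Sh74]{Sh} J.~A.~Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. 100 (1974), 171--193.

\bibitem[Yu23]{Yu} H.~Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023), 423--531. Theorem numbers refer to arXiv:1807.04659.

\end{thebibliography}
\end{document}
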